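\documentclass[10pt,leqno,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}

\title{Platonic black holes in Einstein--Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
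We prove that the $SU(2)$ Einstein--Yang--Mills equations, with no Higgs field and no cosmological constant, have static asymptotically flat black hole solutions whose group of spatial isometries is finite. For every small value of the surface gravity there is one with exactly the symmetries of a cube and one with exactly those of a dodecahedron. They carry no electric or magnetic charge.

This confirms a conjecture made by Kleihaus and Kunz in 1997.
\end{abstract}

\section{Introduction}

Consider the Einstein--Yang--Mills equations
\begin{equation}\label{eq:EYM}
\begin{cases}
\Ric(\mathbf g)=\alpha T,\qquad T_{ab}:=\langle F_{ac},F_b{}^c\rangle-\frac14\langle F_{cd},F^{cd}\rangle\mathbf g_{ab},\\
d_A^*F=0,
\end{cases}
\end{equation}
where $\mathbf g$ is a Lorentzian metric in dimension four, $A$ is an $SU(2)$-connection with curvature $F=F_A=dA+A\wedge A$, and $\alpha>0$. The value of $\alpha$ can be changed by rescaling $\mathbf g$.

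A solution is \emph{static and purely magnetic} if $\mathbf g=-U^2dt^2+g_M$ on $\R\times M$, where $U>0$, $g_M$ and $A$ are defined on a three-manifold $M$. In terms of the magnetic field $B:=*F$, the equations become
\begin{equation}\label{eq:static}
\begin{cases}
\Ric(g_M)-U^{-1}\nabla^2U=\alpha\big(\frac12|B|^2g_M-\langle B\otimes B\rangle\big),\\
\Delta U=\frac\alpha2|B|^2U,\qquad d_A(UB)=0.
\end{cases}
\end{equation}
By a \emph{static black hole} we mean a smooth solution to \eqref{eq:static} on $M=(1,\infty)\times S^2$ with the following two properties:
\begin{itemize}
\item[$(H_1)$] In suitable coordinates $x$ near infinity, $(g_M)_{ij}-\delta_{ij}$ and $U-1$ are $O(|x|^{-3/4})$, $|B|=O(|x|^{-2})$, and each derivative gains a factor $|x|^{-1}$.
\item[$(H_2)$] $(\mathbf g,A)$ extends analytically across a bifurcate Killing horizon of $\partial_t$, whose bifurcation sphere is the inner boundary of $M$.
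\end{itemize}

In vacuum and in Einstein--Maxwell theory, static black holes are spherically symmetric by Israel's theorem \cite{is}. For \eqref{eq:EYM}, spherically symmetric black holes with a nonabelian field were found numerically in \cite{vg1,b1,km}, soon after the particle-like solutions of Bartnik and McKinnon \cite{bm}. Their existence was proved by Smoller, Wasserman and Yau \cite{swy}.

Kleihaus and Kunz \cite{kk} computed static black holes of \eqref{eq:EYM} which are only axially symmetric. At the end of that paper they conjectured that the theory also has static black holes with only discrete, crystal-like, symmetries. Kleihaus, Kunz and Myklevoll \cite{kkm} gave numerical support to this conjecture in a model where gravity is replaced by a scalar field. As far as we know, such solutions to \eqref{eq:EYM} have not been constructed, even numerically.

There is related evidence in other theories. Ridgway and Weinberg \cite{rw} found, perturbatively, charged static black holes without rotational symmetry in the presence of a massive vector field, and numerical examples with a scalar field are given in \cite{hrsf}. Rigorous constructions of nonspherical static solutions are available when there is a cosmological constant; see \cite{acd,cdk,lr}. These solutions are not asymptotically flat.

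Our main result settles the conjecture.

\begin{theorem}\label{thm:main}
Let $\alpha=1$ and let $G\subset O(3)$ be the full symmetry group of the cube or of the dodecahedron. There exists $\kappa_0>0$ such that, for every $\kappa\in(0,\kappa_0)$, there is a static black hole $(g_M,U,A)$ with surface gravity $\kappa$ and the following properties.
\begin{itemize}
\item[$(i)$] The isometry group of $(M,g_M)$ is $G$. It preserves $U$ and, up to gauge, $A$.
\item[$(ii)$] Every Killing field of $(\R\times M,\mathbf g)$ is a constant multiple of $\partial_t$.
\item[$(iii)$] $A$ is not flat and $|B|=o(|x|^{-2})$. In particular, the magnetic charge is zero.
\end{itemize}
\end{theorem}

These black holes are large: the area of the horizon is $(1+o(1))\pi\kappa^{-2}$ as $\kappa\to0$. We make no claim about small black holes, solutions without horizon, or stability.

After rescaling, we may take the surface gravity to be $\frac12$ and $\alpha=4\kappa^2$ to be small. The limit $\alpha=0$ is the Yang--Mills equation on the Schwarzschild background, as is well known in the spherical case \cite{vg2}. We have no nondegenerate solution of this limit problem to perturb. Instead, we truncate the stress tensor, solve for the metric in terms of the connection, and apply a mountain pass argument to the resulting functional. A priori estimates then show that the truncation is inactive.

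We work with connections that are equivariant under a homomorphism $\rho:G\to SO(3)$. It is chosen so that an equivariant solution with a spherically symmetric stress tensor is either flat or an abelian monopole of charge at least $n$, where $n=4$ for the cube and $n=7$ for the dodecahedron. Such a monopole has energy at least $n^2$, and we show that the mountain pass level lies strictly between $0$ and $n^2$.

Several of these ideas have a history. Equivariance under a homomorphism is used to obtain nonradial solutions of Schr\"odinger equations and systems in \cite{bw,cp}, and an equivariant Morse theory for the Yang--Mills functional is developed in \cite{p}. Minimax over paths joining gauge equivalent vacua goes back to Taubes \cite{t} and Manton \cite{m}. Bizo\'n \cite{b2} described it for spherically symmetric fields on the Schwarzschild background. Our test paths are built from the rational maps that Houghton, Manton and Sutcliffe \cite{hms} used for monopoles and Skyrmions; the cubic one also appears in \cite{kkm}. The use of dilations to select a good Palais--Smale sequence is in the spirit of \cite{j}. We treat the horizon by passing to Riemannian signature, as in \cite{acd,cdk}.

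Section \ref{sec:setting} describes the class of connections and its mountain pass geometry. In Section \ref{sec:metric} we eliminate the metric, and in Section \ref{sec:mp} we find a critical point of the truncated functional. Section \ref{sec:existence} shows that it gives a black hole, and Section \ref{sec:symmetry} contains the proof of Theorem \ref{thm:main}. Two computations are left to the appendix.

\section{The equivariant setting}\label{sec:setting}

We identify $SU(2)$ with the unit quaternions and $\mathfrak{su}(2)$ with $\operatorname{Im}\HH=\R^3$. The norm on $\mathfrak{su}(2)$ is twice the Euclidean one, so that $\operatorname{ad}e$ generates rotations of unit speed when $|e|=1$. The group $SO(3)$ acts on $\HH$ by algebra automorphisms.

Let $X=\R^2\times S^2$ carry the Riemannian Schwarzschild metric
$$g_0=N^2d\tau^2+N^{-2}dr^2+r^2g_{S^2},\qquad N^2=1-\tfrac1r,\quad r\ge1,\quad\tau\in\R/4\pi\mathbb Z.$$
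It is complete, analytic and Ricci-flat, and $O(2)\times O(3)$ acts on it by isometries. The fixed point set of $O(2)$ is $\Sigma:=\{r=1\}$, and $(X\smallsetminus\Sigma)/O(2)=M$. Objects on $M$ are identified with their pull-backs to $X\smallsetminus\Sigma$, and norms refer to $g_0$ unless we say otherwise. We write $dv_0$ for the volume element of $g_0$ and $d\mu:=dv_0/16\pi^2$.

The coordinate $s:=r+\log(r-1)$ identifies $M$ with $\R\times S^2$. Set $K_j:=[-j,j]\times S^2$ and $V(s):=N^2/r^2$. Then
\begin{equation}\label{eq:V}
\int_\R V\,ds=1,\qquad V\le\frac4{27},\qquad\frac{V'}{V}=\frac{3-2r}{r^2}.
\end{equation}
Given a connection $A$ on $M$, write $F_A=ds\wedge F^{\mathrm r}+F^{\mathrm t}\vol_{S^2}$ and
$$k(s):=\int_{S^2}|F^{\mathrm r}|^2d\omega,\qquad p(s):=V(s)\int_{S^2}|F^{\mathrm t}|^2d\omega,$$
where these two norms are those of the unit sphere and $d\omega$ is its invariant probability measure. The energy of $A$ is
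$$E_0(A):=\int_X|F_A|^2d\mu=\int_\R(k+p)\,ds,$$
and we set $e_S(A):=\int_{-S}^S(k+p)\,ds$.

We shall use two theorems of Uhlenbeck \cite{u}; see also \cite[Theorems A, A$'$ and B]{w}.
\begin{itemize}
\item[$(U_1)$] If a sequence of $H^1_{\rm loc}$ connections on $M$, or on $K_1$, has curvatures bounded in $L^2_{\rm loc}$, then a subsequence converges weakly in $H^1_{\rm loc}$ after $H^2_{\rm loc}$ gauge transformations.
\item[$(U_2)$] If $A$ is an $H^1$ connection on the unit ball of $\R^4$ and $\|F_A\|_{L^2}$ is small enough, then $A$ is $H^2$ gauge equivalent to some $\tilde A$ with $d^*\tilde A=0$ and $\|\tilde A\|_{H^1}\le C\|F_A\|_{L^2}$.
\end{itemize}

Next we describe the symmetries. Let $\zeta$ be a stereographic coordinate on $S^2$, and take the following data:
$$\begin{array}{lllll}
\text{cube:}&m=4,&n=4,&b=1,&R(\zeta)=\dfrac{2\sqrt3\,\zeta^2}{\zeta^4+1},\\[3mm]
\text{dodecahedron:}&m=5,&n=7,&b=\frac{\sqrt5-1}2,&R(\zeta)=\dfrac{\zeta^7-7\zeta^2}{7\zeta^5+1}.
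\end{array}$$
The group $\Gamma:=G\cap SO(3)$ is generated by $\gamma_1\zeta:=e^{2\pi i/m}\zeta$ and $\gamma_2\zeta:=\frac{b-\zeta}{1+b\zeta}$, and $G$ is generated by $\Gamma$ and $\zeta\mapsto\bar\zeta$. The action of $\Gamma$ on $S^2$ has three exceptional orbits. Their stabilizers have orders $2$, $3$ and $m$, and are generated, up to conjugation, by $\gamma_2$, $\gamma_1\gamma_2$ and $\gamma_1$. Substituting, and using $b^2=1-b$ in the second case, one finds
$$R(\bar\zeta)=\overline{R(\zeta)},\qquad R\circ\gamma_1=e^{4\pi i/m}R,\qquad R\circ\gamma_2=\frac{\sqrt3-R}{1+\sqrt3R}\ \text{ or }\ \frac{bR+1}{R-b},$$
respectively. So $R$ defines a map $u:S^2\to S^2\subset\operatorname{Im}\HH$ of degree $n$ such that $u\circ\gamma=\sigma(\gamma)u$, where $\sigma:G\to O(3)$ is a homomorphism with $\det\sigma(\gamma)=\det\gamma$. Define
$$\rho:G\to SO(3),\qquad\rho(\gamma):=(\det\gamma)\,\sigma(\gamma).$$
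The formulas above show that
\begin{equation}\label{eq:angles}
\rho(\gamma_2),\ \rho(\gamma_1\gamma_2),\ \rho(\gamma_1)\ \text{ are rotations by }\ \pi,\ \tfrac{2\pi}3,\ \tfrac{4\pi}m,
\end{equation}
and that $\rho(\gamma_1)$ and $\rho(\gamma_2)$ have different axes. Our space of connections is
$$\cA:=\{A\in H^1_{\rm loc}(M):E_0(A)<\infty,\ \gamma^*A=\rho(\gamma)A\ \text{ for all }\gamma\in G\}.$$
Convergence in $\cA$ means convergence of $A$ in $H^1_{\rm loc}$ and of $F_A$ in $L^2(\mu)$. Regarding $u$ as a map $M\to SU(2)$, we have two flat connections in $\cA$, namely $0$ and $A_*:=u^{-1}du$. A \emph{path} will always mean a continuous path in $\cA$ from $0$ to $A_*$.

We also need a gauge invariant form of the symmetry. We call a connection \emph{$\rho$-symmetric} if the action of $G$ lifts to a continuous action on the adjoint bundle, by rotations of the fibers, which preserves the connection and is such that each $\gamma$ acts over its fixed points by a rotation conjugate to $\rho(\gamma)$. Every $A\in\cA$ is $\rho$-symmetric. This property is preserved by $H^2_{\rm loc}$ gauge transformations, which are continuous. It also passes to weak $H^1_{\rm loc}$ limits. Indeed, the lift $v$ of $\gamma$ satisfies $|dv|\le C(|A|+|\gamma^*A|)$, so the lifts are bounded in $W^{1,6}_{\rm loc}$ and a subsequence converges locally uniformly.

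\begin{lemma}\label{lem:flux}
Let $A$ be a smooth $\rho$-symmetric connection on $\R\times S^2$ with $F_A=e\otimes f$, where $e$ is a parallel section with $|e|=1$ and $f$ is a real $2$-form with $\int_{S^2}f\ne0$. Then $\int_{S^2}|F^{\mathrm t}|^2d\omega\ge n^2$ on every sphere $\{s\}\times S^2$. In particular, $E_0(A)\ge n^2$.
\end{lemma}

\begin{proof}
The form $f$ is closed, so its flux is the same through all spheres. The lift of $\gamma\in\Gamma$ sends $e$ to $\pm e$. The sign is $+$, because the lift preserves $F_A$ and $\gamma$ preserves the flux. Hence $e^\perp$ is a $\Gamma$-equivariant oriented plane bundle over $S^2$, with Euler number $\chi=\pm\frac1{2\pi}\int_{S^2}f$.

Choose an equivariant section with isolated zeros. If the stabilizer of a point has order $l$ and acts on the fiber with weight $w$, the index of the section there is congruent to $w$ modulo $l$. The remaining zeros lie in free orbits. So, by \eqref{eq:angles},
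$$\chi\equiv|\Gamma|\big(\tfrac12\pm\tfrac13\pm\tfrac2m\big)\pmod{|\Gamma|}.$$
This reads $\chi\equiv\pm8\pmod{24}$ for the cube, and $\chi\equiv\pm14$ or $\pm26\pmod{60}$ for the dodecahedron. Thus $|\chi|\ge2n$ and $\int|F^{\mathrm t}|\,d\omega\ge n$. The Cauchy--Schwarz inequality and \eqref{eq:V} finish the proof.
\end{proof}

\begin{lemma}\label{lem:upper}
There exist $\Lambda<n^2$ and a path along which $E_0<\Lambda$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $u$ and $\cI:=\int J^2d\omega$. Since $u$ is conformal, $\int|du|^2d\omega=2n$ in the Euclidean norm. For a function $w(s)$, the connection $A_w:=\frac12(1-w)A_*$ has curvature $-\frac12w'\,ds\wedge A_*-\frac14(1-w^2)\,du\wedge du$. Therefore
$$E_0(A_w)=\int_\R\big(2n\,w'^2+\cI\,V(1-w^2)^2\big)ds.$$
Take $w=\tanh(a(s-\theta))$ with $a^2=\frac{2\cI}{27n}$. For every $\theta\in\R$, \eqref{eq:V} gives
\begin{equation}\label{eq:kink}
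E_0(A_w)\le\frac43\Big(2na+\frac{4\cI}{27a}\Big)=\Big(\frac{512}{243}\,n\,\cI\Big)^{1/2}<n^2,
\end{equation}
where the last inequality is Lemma \ref{lem:I}.

For $|\theta|\ge\theta_0$ replace $a$ by $a\sqrt{\theta_0/|\theta|}$. The first term of the energy decreases and tends to $0$ as $|\theta|\to\infty$. The second one is at most
$$\cI\operatorname{sech}^4\big(\tfrac a2\sqrt{\theta_0|\theta|}\,\big)+\cI\int_{|s|\ge|\theta|/2}V\,ds.$$
So, if $\theta_0$ is large, the bound \eqref{eq:kink} persists. Moreover $A_w\to0$ in $\cA$ as $\theta\to-\infty$, and $A_w\to A_*$ as $\theta\to\infty$.
\end{proof}

\begin{lemma}\label{lem:lower}
There exists $\delta_0>0$ such that $\max E_0\ge\delta_0$ on every path.
\end{lemma}

\begin{proof}
Give $K_1$ the product metric, and let $\Delta_A$ be the operator associated to the quadratic form $\int_{K_1}|d\psi+A\psi|^2$ on $H^1(K_1,\HH)$. Its eigenvalues are gauge invariant and depend continuously on $A\in L^4(K_1)$. Let $\lambda_1$ be the first positive eigenvalue of $\Delta_0$.

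There is $\delta_0>0$ such that $\lambda_1/2$ is not an eigenvalue of $\Delta_A$ if $E_0(A)<\delta_0$. Indeed, if $E_0(A_j)\to0$ then, by $(U_1)$, a subsequence converges in $L^4(K_1)$, up to gauge, to a flat connection. This connection is trivial, because $K_1$ is simply connected.

For $A\in\cA$, the subspace of those $\psi$ with $\psi\circ\gamma=\rho(\gamma)\psi$ for all $\gamma\in G$ reduces $\Delta_A$. Let $\lambda(A)$ be the lowest eigenvalue on it. Taking $\psi=1$ we get $\lambda(0)=0$. The kernel of $\Delta_{A_*}$ consists of the functions $u^{-1}c$ with $c\in\HH$, and such a function lies in the subspace only if $\rho(\gamma)c=(\det\gamma)c$ for all $\gamma$. The elements $\gamma_1,\gamma_2$ force $c$ to be real, and then a reflection forces $c=0$. Hence $\lambda(A_*)\ge\lambda_1$. By continuity, every path contains a point where $\lambda=\lambda_1/2$.
\end{proof}

\section{The elimination of the metric}\label{sec:metric}

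Fix $\nu:=\frac34$. We write $W^j_\beta$ for the spaces of $O(2)\times G$-invariant tensor fields on $X$ with finite norm
$$\|f\|_{j,\beta}:=\sum_{i\le j}\Big(\int_X|r^{\beta+i}\nabla^if|^6\,r^{-3}d\mu\Big)^{1/6}.$$
By the Sobolev embedding, $|h|+r|\nabla h|\le Cr^{-\nu}\|h\|_{2,\nu}$. As $\nu>\frac12$, the $L^2$ pairing of $W^2_\nu$ and $W^0_{\nu+2}$ is continuous. Let $\Delta_L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian of $g_0$ on symmetric $2$-tensors. Its spectrum was studied in \cite{gpy}. The symmetries allow a short proof of what we need.

\begin{lemma}\label{lem:iso}
$\Delta_L:W^2_\nu\to W^0_{\nu+2}$ is an isomorphism.
\end{lemma}

\begin{proof}
Near infinity, $\Delta_L$ acts on invariant tensors as a system on $\R^3$ of the form $-\Delta+O(r^{-1})\partial^2+O(r^{-2})\partial+O(r^{-3})$. By the theory of such operators \cite{ba,lm}, it is Fredholm for every weight in $(0,1)$, its kernel is the same for all these weights, and its cokernel for the weight $\nu$ is its kernel for the weight $1-\nu$. So it suffices to prove injectivity.

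Let $\Delta_Lh=0$, and write $h=h_0+h_1$, where $h_0$ is the average of $h$ over $SO(3)$. Both terms lie in the kernel.

There are no $\Gamma$-invariant spherical harmonics of degree $1$, $2$ or $3$. So $h_1$ contains only representations of $SO(3)$ with $\ell\ge4$. If $e_1,e_2$ is an orthonormal frame tangent to an $SO(3)$-orbit, then $\nabla_{e_i}=\widehat\nabla_{e_i}+\frac NrJ_i$. Here $\widehat\nabla$ is the sum of the tangential and normal connections of the orbit, and $J_i$ generates the rotations in the plane of $e_i$ and $\partial_r$. On symmetric $2$-tensors, $\sum_i|J_ih|^2\le6|h|^2$. The components of $h_1$ have spin weights $|j|\le2$, and on them $r^2\widehat\nabla^*\widehat\nabla=\ell(\ell+1)-j^2\ge16$. Thus $\|\nabla h_1\|\ge r^{-1}(4-\sqrt6N)\|h_1\|$ in $L^2$ of each orbit.

The curvature operator of $g_0$ is diagonal. The sectional curvature is $r^{-3}$ on the $(\tau,r)$-plane and on the plane tangent to $S^2$, and $-\frac12r^{-3}$ on the mixed planes. Hence $\mathring R\le2r^{-3}=2(1-N^2)r^{-2}$, and
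$$0=\int_X\langle\Delta_Lh_1,h_1\rangle\ge\int_X\big((4-\sqrt6N)^2-4(1-N^2)\big)\frac{|h_1|^2}{r^2}.$$
As $\sqrt6N+2\sqrt{1-N^2}\le\sqrt{10}<4$, we get $h_1=0$.

The trace and the divergence of $h_0$ decay and are annihilated by $\nabla^*\nabla$. They vanish by the maximum principle, so $h_0$ solves the linearized equation $\Ric'(g_0)h_0=0$. Write
$$h_0=a_1N^2d\tau^2+a_2N^{-2}dr^2+a_3r^2g_{S^2},\qquad\xi:=\tfrac12ra_3\,\partial_r.$$
On $r>1$, the tensor $h_0-\mathcal L_\xi g_0$ is tangent to the family $e^{2\psi}f\,d\tau^2+f^{-1}dr^2+r^2g_{S^2}$. For this family the vacuum equations include $(r(1-f))_r=0$ and $\psi_r=0$. Their linearizations give $\dot f=-c_1/r$ and $\dot\psi=c_2$.

Now $\tr h_0=0$ says that $\operatorname{div}\xi=-c_2$. Since $a_3\to0$ at infinity, $c_2=0$ and $\xi=c_3r^{-2}\partial_r$. Then $a_3=2c_3r^{-3}$ and $a_1N^2=c_3r^{-4}-c_1r^{-1}$. As $a_1$ is bounded, $c_1=c_3$ and $a_1(1)=-3c_3$. Therefore $a_2(1)=-a_1(1)-2a_3(1)=-c_3$. But continuity of $h_0$ on $\Sigma$ requires $a_1(1)=a_2(1)$. So $c_3=0$ and $h_0=0$.
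\end{proof}

For a small symmetric tensor $h$ set $g:=g_0+h$ and $\bar h:=h-\frac12(\tr h)g_0$. Let $\delta=-\operatorname{div}_{g_0}$ and let $\operatorname{Ein}(g)$ be the Einstein tensor. Define a symmetric tensor $\cE(h)$ and a symmetric endomorphism $\mm(h)$ of $\Lambda^2T^*X$ by the pointwise identities
\begin{align*}
\langle\cE(h),\dot h\rangle\,dv_0&=\langle\operatorname{Ein}(g),\dot h\rangle_g\,dv_g+\big\langle\overline{\delta^*\delta\bar h},\dot h\big\rangle\,dv_0,\\
\langle F+\mm(h)F,F\rangle\,dv_0&=|F|_g^2\,dv_g.
\end{align*}
Then $\cE$ is the Euler--Lagrange operator of $-\int\operatorname{Scal}(g)\,dv_g+\frac12\int|\delta\bar h|^2dv_0$. It is a smooth map from a neighborhood of $0$ in $W^2_\nu$ to $W^0_{\nu+2}$, and $\cE'(0)h=\frac12\overline{\Delta_Lh}$. The function $\mm$ is analytic and $\mm(0)=0$.

Given a field $Q$ of symmetric endomorphisms of $\Lambda^2T^*X$, consider the equation
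\begin{equation}\label{eq:h}
\cE(h)+\alpha\,\mm'(h)^*Q=0.
\end{equation}
If $Q=F\otimes F$, with the Lie algebra indices contracted, this says that
\begin{equation}\label{eq:reduced}
\langle\operatorname{Ein}(g)-\alpha T,\dot h\rangle_g\,dv_g+\big\langle\overline{\delta^*\delta\bar h},\dot h\big\rangle\,dv_0=0\qquad\text{for all }\dot h,
\end{equation}
where $T$ is computed with $g$.

Let $L\ge1$ be a parameter, to be fixed in Section \ref{sec:existence}. Until then, $C$ denotes constants independent of $L$ and $\alpha$, and $C_L$ denotes constants independent of $\alpha$. ``For small $\alpha$'' means for $0<\alpha\le\alpha_0(L)$. Let $\cQ$ be the set of invariant measurable $Q$ with $|Q|\le4L^2r^{-4}$. It is convex and bounded in $W^0_{\nu+2}$.

\begin{proposition}\label{prop:W}
For small $\alpha$ there are a Lipschitz map $\cQ\ni Q\mapsto h_Q\in W^2_\nu$ solving \eqref{eq:h} and a function $W:\cQ\to\R$ such that $\|h_Q\|_{2,\nu}+|W(Q)|\le C_L\alpha$ and
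\begin{equation}\label{eq:W}
W(Q_1)-W(Q_0)=\int_0^1\!\!\int_X\langle\mm(h_{Q_\theta}),Q_1-Q_0\rangle\,d\mu\,d\theta,
\end{equation}
where $Q_\theta:=(1-\theta)Q_0+\theta Q_1$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:iso} and the implicit function theorem give $h_Q$ as a smooth function of $\alpha Q\in W^0_{\nu+2}$, vanishing at $0$. Since $\cE$ is an Euler--Lagrange operator, $\cE'(h)$ is symmetric on compactly supported tensors, and hence on $W^2_\nu$ by density. So $\mathcal S(h):=\int_0^1\int_X\langle\cE(\theta h),h\rangle\,d\mu\,d\theta$ has $L^2$ gradient $\cE$. Set
$$W(Q):=\alpha^{-1}\mathcal S(h_Q)+\int_X\langle\mm(h_Q),Q\rangle\,d\mu.$$
By \eqref{eq:h} this expression is stationary with respect to $h$. Therefore $W'(Q)\dot Q=\int\langle\mm(h_Q),\dot Q\rangle\,d\mu$, which gives \eqref{eq:W}. The bound on $W$ follows, as $W(0)=0$.
\end{proof}

Fix a smooth nonincreasing function $\eta:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For an $\mathfrak{su}(2)$-valued $2$-form set
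$$q(Z):=\eta(|Z|/L)\,Z\otimes Z,\qquad Q(F):=r^{-4}q(r^2F).$$
The \emph{truncated functional} is
$$E(A):=E_0(A)+W(Q(F_A)),\qquad A\in\cA.$$
It is continuous, by dominated convergence, and $|E-E_0|\le C_L\alpha$. For $h=h_Q$ with $Q\in\cQ$, define
$$\bb_h(F):=\tfrac12r^{-2}q'(r^2F)^*\mm(h).$$
This is a gauge equivariant function of $F$ and of the point $x\in X$. Since $q$ is smooth, compactly supported and quadratic near $0$,
\begin{equation}\label{eq:b}
\bb_h(0)=0,\qquad|\partial_F\bb_h|\le C_L\alpha,\qquad|\nabla_x\bb_h(F)|\le C_L\alpha\,r^{-1}|F|.
\end{equation}
Note also that
\begin{equation}\label{eq:inactive}
Q(F)=F\otimes F\quad\text{and}\quad\bb_h(F)=\mm(h)F\qquad\text{where }r^2|F|<L.
\end{equation}
For a compactly supported $1$-form $a\in H^1(M)$ set $\|a\|_A:=\|d_Aa\|_{L^2}+\|a\|_{L^4}$ and
$$E'(A)a:=2\int_X\langle F_A+\bb_h(F_A),d_Aa\rangle\,d\mu,\qquad h=h_{Q(F_A)}.$$

\begin{lemma}\label{lem:variations}
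\begin{itemize}
\item[$(a)$] Let $A\in\cA$ with $E_0(A)\le n^2+1$, and let $a$ be equivariant, supported in $K_j$, with $\|a\|_A\le1$. Then, for $\lambda\in[0,1]$,
$$E(A+\lambda a)\le E(A)+\lambda E'(A)a+C_{L,j}\lambda^{4/3}.$$
\item[$(b)$] Let $y\in C^\infty_c(\R)$ or $y(s)=s$, let $\vp_\lambda$ be the flow of $y\partial_s$, and let $F^\lambda$ be the push-forward of $F=F_A$ by $\vp_\lambda$. Then
$$\int_X|F^\lambda|^2d\mu=\int_\R\Big(\frac k{\vp_\lambda'}+\frac{\vp_\lambda'\,V\circ\vp_\lambda}{V}\,p\Big)ds$$
and, for any fixed $h=h_Q$ with $Q\in\cQ$,
$$\Big|\frac d{d\lambda}\int_X\langle\mm(h),Q(F^\lambda)\rangle\,d\mu\Big|\le C_L\alpha\int_\R r^{-\nu}V\Big(|y'|+\frac{|y|}r\Big)ds.$$
\end{itemize}
\end{lemma}

\begin{proof}
$(a):$ The curvature changes by $\Phi=\lambda d_Aa+\lambda^2a\wedge a$, and $\|\Phi\|_{L^2}\le C\lambda$. The change in $Q$ is supported in $K_j$ and bounded by $C_{L,j}\min\{1,|\Phi|\}$. So its $W^0_{\nu+2}$ norm is $O(\lambda^{1/3})$, and so is the change in $h$ in the uniform norm. Insert this in \eqref{eq:W} and expand $q$ to first order.

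$(b):$ The orthonormal frames adapted to $\tau$, $s$ and $S^2$ are parallel along radial lines. In these frames $r^2F$ has components $(V^{-1/2}F^{\mathrm r},F^{\mathrm t})$, and $r^{-4}d\mu=V\,ds\,d\omega$. A change of variable gives the first formula. It also turns the second integral into
$$\iint\vp_\lambda'\,V(\vp_\lambda)\Big\langle\mm(h)(\vp_\lambda,\omega),\ q\Big(\frac{F^{\mathrm r}}{\vp_\lambda'\,V(\vp_\lambda)^{1/2}},F^{\mathrm t}\Big)\Big\rangle ds\,d\omega.$$
The logarithmic $\lambda$-derivatives of $\vp_\lambda'$ and $V(\vp_\lambda)$ are $y'$ and $yV'/V$, evaluated at $\vp_\lambda$. Now differentiate, use the bounds
$$|V'/V|\le2/r,\qquad|q(Z)|+|Z||q'(Z)|\le C_L,\qquad|\mm(h)|+r|\partial_s\mm(h)|\le C_L\alpha\,r^{-\nu},$$
and undo the change of variable.
\end{proof}

\section{The mountain pass argument}\label{sec:mp}

Let $c$ be the infimum, over all paths, of the maximum of $E$. By Lemmas \ref{lem:upper} and \ref{lem:lower}, for small $\alpha$ we have
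\begin{equation}\label{eq:c}
c\ge\tfrac34\delta_0\qquad\text{and}\qquad c+\sup|E-E_0|<\Lambda.
\end{equation}
The energy of a Palais--Smale sequence could escape to infinity or into the horizon. We first show that there is a sequence for which this does not happen to all of the energy.

\begin{lemma}\label{lem:PS}
For small $\alpha$ there exist $S,\delta_1>0$ and $A_j\in\cA$ such that
$$E(A_j)\le c+\tfrac1j,\qquad e_{2S}(A_j)\ge\delta_1,\qquad|E'(A_j)a|\le\tfrac1j\|a\|_{A_j}$$
for every $a\in H^1(M)$ supported in $K_j$.
\end{lemma}

\begin{proof}
By \eqref{eq:V}, $sV'/V$ tends to $-2$ as $s\to\infty$ and to $-\infty$ as $s\to-\infty$. Fix $S$ such that $sV'/V\le-\frac32$ for $|s|\ge S$. For $\lambda\in[0,\frac12]$ let $A^\lambda$ be the push-forward of $A$ by $s\mapsto e^\lambda s$. Then $e^\lambda V(e^\lambda s)\le e^{-\lambda/2}V(s)$ for $|s|\ge S$. It follows that $(\lambda,A)\mapsto A^\lambda$ is continuous into $\cA$. This map fixes $0$ and $A_*$. Lemma \ref{lem:variations}$(b)$ and \eqref{eq:W} give a constant $C_1$ such that
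\begin{gather*}
E(A^\lambda)\le E(A)-\tfrac\lambda4E_0(A)+C_1\lambda\,e_S(A)+C_L\alpha\lambda,\\
e_{2S}(A^\lambda)\ge C_1^{-1}e_S(A).
\end{gather*}
Set $\delta_2:=\delta_0/32C_1$ and $\delta_1:=\delta_2/2C_1$. If $\alpha$ is small, $e_S(A)\le\delta_2$ and $E(A)\le c+\eps$, then \eqref{eq:c} yields
$$E(A^\lambda)\le\big(1-\tfrac\lambda4\big)E(A)+\tfrac\lambda8\delta_0\le c+\eps-\tfrac\lambda{16}\delta_0.$$

Let $0<\eps<\delta_0/64$ and take a path on which $E\le c+\eps$. Replace each of its points $A$ by $A^\lambda$, where $\lambda$ is a continuous function of $e_S(A)$, equal to $\frac12$ if $e_S(A)\le\delta_2/2$ and to $0$ if $e_S(A)\ge\delta_2$. We obtain a path $(A_\theta)$ on which $E\le c+\eps$, and such that
\begin{equation}\label{eq:Theta}
e_{2S}(A_\theta)\ge\delta_1\qquad\text{on the compact set }\ \Theta:=\{\theta:E(A_\theta)\ge c-\tfrac1{64}\delta_0\}.
\end{equation}

Suppose that, for some $j$, there is no $A_j$ as in the statement. Averaging $a$ over $G$ does not change $E'(A)a$ and does not increase $\|a\|_A$. So, if $\eps<\frac1j$, for each $\theta\in\Theta$ there is an equivariant $a$, supported in $K_j$, with $\|a\|_{A_\theta}<1$ and $E'(A_\theta)a<-\frac1j$. These conditions are open in $\theta$. A partition of unity gives a continuous family $a_\theta$, vanishing at the endpoints, with $\|a_\theta\|_{A_\theta}\le1$ and $E'(A_\theta)a_\theta\le0$ for all $\theta$, and with $E'(A_\theta)a_\theta\le-\frac1j$ on $\Theta$. By Lemma \ref{lem:variations}$(a)$,
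$$\max_\theta E(A_\theta+\lambda a_\theta)\le\max\big\{c+\eps-\tfrac\lambda j,\ c-\tfrac1{64}\delta_0\big\}+C_{L,j}\lambda^{4/3}.$$
The constant does not depend on $\eps$. Choosing first $\lambda$ and then $\eps$ small, we make the right-hand side less than $c$. This contradicts the definition of $c$.
\end{proof}

\begin{theorem}\label{thm:critical}
For small $\alpha$ there is a $\rho$-symmetric connection $A\in H^1_{\rm loc}(M)$ with $0<E_0(A)\le\Lambda$ such that, for $h=h_{Q(F_A)}$,
\begin{equation}\label{eq:weak}
\int_X\langle F_A+\bb_h(F_A),d_Aa\rangle\,d\mu=0
\end{equation}
for every compactly supported $a\in H^1(M)$.
\end{theorem}

\begin{proof}
Let $A_j$ be as in Lemma \ref{lem:PS}, and set $F_j:=F_{A_j}$ and $h_j:=h_{Q(F_j)}$. The tensor $h_j$ and the three inequalities of that lemma are gauge invariant. So, by $(U_1)$, we may assume that $A_j\rightharpoonup A$ in $H^1_{\rm loc}$ and $A_j\to A$ in $L^4_{\rm loc}$. We may also assume that $h_j$ converges locally uniformly. The limit $A$ is $\rho$-symmetric, $F_j\rightharpoonup F:=F_A$ in $L^2_{\rm loc}$, and $E_0(A)\le\Lambda$ by \eqref{eq:c}.

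Let $0\le\psi\in C^\infty_c(M)$ and $a_j:=\psi(A_j-A)$. Then $\|a_j\|_{A_j}$ is bounded and $d_{A_j}a_j=\psi(F_j-F)+o(1)$ in $L^2$. Hence
$$\int\psi\,\langle F_j+\bb_{h_j}(F_j),F_j-F\rangle\,d\mu\to0.$$
The same is true with $F+\bb_{h_j}(F)$ in the first slot, because this sequence converges strongly in $L^2_{\rm loc}$. Subtracting, and using $|\partial_F\bb_{h_j}|\le\frac12$, we find that $F_j\to F$ in $L^2_{\rm loc}$. In particular, $e_{2S}(A)\ge\delta_1$.

By dominated convergence, $Q(F_j)\to Q(F)$ in $W^0_{\nu+2}$. So $h_j\to h_{Q(F)}$, and \eqref{eq:weak} follows by passing to the limit.
\end{proof}

\section{Existence of a black hole}\label{sec:existence}

Let $A$ and $h$ be given by Theorem \ref{thm:critical}, and let $F=F_A$. Our aim is to bound $r^2|F|$ independently of $L$.

For $x\in X$ and small $\theta>0$, let $B(x,\theta)$ be the geodesic ball of radius $\theta r(x)$ about $x$. It is taken in $X$ if $r(x)\le4$, and in the covering $\R\times M$ of $X\smallsetminus\Sigma$ otherwise. We identify it with the unit ball of $\R^4$ by rescaled normal coordinates. As $\theta\to0$, the rescaled metrics converge smoothly to the Euclidean one, uniformly in $x$.

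The form $F+\bb_h(F)$ is $O(2)$-invariant, so it has no $d\tau$ component. Hence \eqref{eq:weak} holds for all test forms on $B(x,\theta)\smallsetminus\Sigma$, invariant or not. We absorb the deviation of the metric into $\bb_h$. By \eqref{eq:b}, the equation then has the form required by Lemma \ref{lem:reg}, provided that $\theta$ is below a universal constant and $\alpha$ is small.

\begin{lemma}\label{lem:pohozaev}
For small $\alpha$ and all $S\ge1$,
$$\int_{|s|\ge S}(k+p)\,ds\le\frac CS.$$
\end{lemma}

\begin{proof}
Apply $(U_2)$ and Lemma \ref{lem:reg} on small balls away from $\Sigma$. We see that $F$ is locally bounded on $M$ and $\nabla_AF\in L^6_{\rm loc}$, so $F\in H^1_{\rm loc}(M)$. Thus we may take $a=\iota_{y\partial_s}F$ in \eqref{eq:weak}, for $y\in C_c^\infty(\R)$. By the Bianchi identity, $d_Aa$ is the Lie derivative of $F$ along $y\partial_s$, up to an infinitesimal gauge transformation. Lemma \ref{lem:variations}$(b)$ therefore gives
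\begin{equation}\label{eq:poh}
\Big|\int_\R\cD(y)\,ds\Big|\le C_L\alpha\int_\R r^{-\nu}V\Big(|y'|+\frac{|y|}r\Big)ds,
\end{equation}
where
$$\cD(y):=y'k-\Big(y'+\frac{yV'}V\Big)p.$$
By approximation, this holds for compactly supported Lipschitz $y$. It also holds for Lipschitz $y$ such that $\cD(y)$ is bounded below by an integrable function. To see this, apply it to $y(s)\eta(|s|/j)$ and note that the term coming from the derivative of the cutoff is $O\big(\int_{|s|\ge j}(k+p)\big)$. We assume that $C_L\alpha\le1$ in \eqref{eq:poh}. As $E_0(A)\le\Lambda$, it suffices to consider large $S$.

Fix $s_1$ with $r(s_1)=3$, so that $1/r\le-V'/V\le2/r$ for $s\ge s_1$. Let $y=0$ on $(-\infty,s_1-1]$, let $y$ be affine on $[s_1-1,s_1]$, and let
$$y=1/V\ \text{ on }[s_1,S],\qquad y=(V(S)V)^{-1/2}\ \text{ on }[S,\infty).$$
On $[s_1,S]$ we have $\cD(y)=y'k\ge0$. On $[S,\infty)$ we have $\cD(y)=y'(k+p)$ with $y'\ge\frac12r(S)$. The interval $[s_1-1,s_1]$ contributes $O(\Lambda)$, and the right-hand side of \eqref{eq:poh} is bounded independently of $S$. So $r(S)\int_S^\infty(k+p)\le C$.

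Next, let $y=0$ for $s\ge0$ and $y'=\min\{|s|,S\}$ for $s<0$. Then $y\le-\frac12|s|y'$. Since $V'/V\to1$ as $s\to-\infty$, we have $\cD(y)\ge y'(k+p)$ outside a compact interval that does not depend on $S$. The right-hand side of \eqref{eq:poh} is again bounded, because $V$ decays exponentially. So $S\int_{-\infty}^{-S}(k+p)\le C$.
\end{proof}

The next proof includes the removal of a singularity of codimension two with trivial holonomy. A general theory is given in \cite{ss}, but here a direct argument is available.

\begin{proposition}\label{prop:bound}
There exist $\theta,C_*>0$, independent of $L$, with the following property for small $\alpha$. On every ball $B(x,\theta)$, the connection $A$ is gauge equivalent, off $\Sigma$, to a connection $\tilde A$ which is defined on the whole ball, solves the equation there, and satisfies $d^*\tilde A=0$ and $\|\tilde A\|_{W^{2,6}(B_{1/2})}\le C$. Moreover, $r^2|F|\le C_*$.
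\end{proposition}

\begin{proof}
The integral $\int_{B(x,\theta)}|F|^2$ is scale invariant, and $|F|$ does not depend on $\tau$. If $r(x)>4$, Lemma \ref{lem:pohozaev} bounds this integral by
$$C\theta\,r(x)\int_{r\ge r(x)/2}(k+p)\,ds\le C\theta.$$
If $r(x)\le4$, the ball meets each $\tau$-circle in $\{s\ge-S\}$ in a fraction at most $C(S)\theta$ of its length. So the integral is at most $C/S+C(S)\theta$. Choosing $S$ and then $\theta$, we make it as small as we wish, uniformly in $x$ and $L$. If the closed ball misses $\Sigma$, we now apply $(U_2)$ and Lemma \ref{lem:reg}.

For the other balls, choose smooth connections $A_j$ on $M$ such that $\|A_j-A\|_{H^1(K_{j+1})}\to0$ and $\|F_{A_j}-F\|_{L^2(K_{j+1})}\to0$. There are $s_j\in[-j-1,-j]$ with $p_j(s_j)\to0$, where $p_j$ is the function $p$ of $A_j$. Put $A_j$ in a gauge with no $ds$ component. On $\{s\le s_j\}$, replace it by the pull-back of its restriction to $\{s_j\}\times S^2$. The result is a locally Lipschitz connection on all of $X$. Its energy in $\{s\le s_j\}$ is
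$$\frac{p_j(s_j)}{V(s_j)}\int_{-\infty}^{s_j}V\,ds\longrightarrow0.$$
Apply $(U_2)$ to these connections on $B(x,\theta)$ and pass to a weak limit $\tilde A\in H^1$. Then $\tilde A$ is small in $H^1$ and $d^*\tilde A=0$. Away from $\Sigma$ the gauge transformations are bounded in $H^2_{\rm loc}$. So, there, $\tilde A$ is gauge equivalent to $A$ and solves the equation.

As $\Sigma$ has codimension two, there are cutoffs $0\le\psi_j\le1$ vanishing near $\Sigma$, with $\psi_j\to1$ a.e. and $\|d\psi_j\|_{L^2}\to0$. Multiplying a smooth test form by $\psi_j$, we see that the equation holds across $\Sigma$. Lemma \ref{lem:reg} applies again.

Finally, $W^{2,6}\subset C^1$ in dimension four. Undoing the rescaling, we get $|F(x)|\le C(\theta r(x))^{-2}$.
\end{proof}

From now on $L:=C_*+1$, so that \eqref{eq:inactive} holds everywhere. The metric $g=g_0+h$ is $O(2)\times G$-invariant, so it has the form $g=U^2d\tau^2+g_M$ on $X\smallsetminus\Sigma$.

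\begin{theorem}\label{thm:existence}
For small $\alpha$, and after a gauge transformation, $(g_M,U,A)$ is a static black hole with surface gravity $\frac12$.
\end{theorem}

\begin{proof}
By \eqref{eq:inactive}, $A$ is a Yang--Mills connection for $g$, and \eqref{eq:reduced} holds. Together with $d^*\tilde A=0$, these equations give a quasilinear system for $(h,\tilde A)\in W^{2,6}$ on each half ball. It has analytic coefficients, and its principal part is a small perturbation of the Laplacian. By Schauder's estimates the solution is smooth, and by Morrey's theorem \cite{mo} it is analytic. In the rescaled coordinates, $\tilde A$ is bounded, $h$ is $O(r^{-\nu})$ in $W^{2,6}$, and the source in \eqref{eq:reduced} is $O(r^{-2})$. So the same estimates give
\begin{equation}\label{eq:decay}
|\nabla^jh|\le C_jr^{-\nu-j},\qquad|\nabla_A^jF|\le C_jr^{-2-j}\qquad\text{for all }j\ge0.
\end{equation}
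The transition functions between the connections $\tilde A$ satisfy $dv=v\tilde A'-\tilde Av$. They are therefore Lipschitz, extend across $\Sigma$, and are analytic. Thus $A$ extends to an analytic connection over $X$. Using Coulomb gauges in dimension three, we may also assume that $A$ is smooth on $M$. It is still $\rho$-symmetric.

We claim that $\xi:=\delta\bar h$ vanishes. Regard $\xi$ as a vector field by means of $g_0$, take $\dot h=\mathcal L_\xi g=2\delta^*\xi+\mathcal L_\xi h$ in \eqref{eq:reduced}, and integrate. By \eqref{eq:decay}, there are no boundary terms at infinity. The first term gives zero, because $\operatorname{Ein}(g)$ and $T$ are divergence free. As $g_0$ is Ricci-flat, $2\int\langle\overline{\delta^*\xi},\delta^*\xi\rangle=\int|\nabla\xi|^2$. Hence
$$\int_X|\nabla\xi|^2\le C\int_X|\nabla\xi|\,|\mathcal L_\xi h|\le C\alpha\int_X|\nabla\xi|\Big(|\nabla\xi|+\frac{|\xi|}r\Big).$$
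Hardy's inequality $\int_1^\infty f^2dr\le4\int_1^\infty(r-1)^2f_r^2\,dr$ and the bound $(r-1)^2\le r^2N^2$ give $\int r^{-2}|\xi|^2\le4\int|\nabla\xi|^2$. So $\xi=0$ for small $\alpha$.

Since $T$ is traceless, $(g,A)$ now solves the Riemannian version of \eqref{eq:EYM}. This reduces to the same system \eqref{eq:static} as the Lorentzian version. Property $(H_1)$ follows from \eqref{eq:decay}.

To prove $(H_2)$, use the normal exponential map of $\Sigma$ for $g$. It gives analytic coordinates $(x_1,x_2,\omega)$, with $x_1+ix_2=\varrho e^{i\tau/2}$, in which
$$g=dx_1^2+dx_2^2+f\,(x_1dx_2-x_2dx_1)^2+g_\varrho.$$
By $O(2)$-invariance, the function $f$ and the metric $g_\varrho$ on $S^2$ are analytic in $(\varrho^2,\omega)$. Use the gauge given by parallel transport along the normal geodesics. As $\iota_{\partial_\tau}F=0$, we get $A(\partial_\tau)=0$, and then $\partial_\tau A=0$. So $A$ is a $1$-form on $S^2$ depending analytically on $\varrho^2$.

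Substituting $x_2=ix_0$ and $\varrho^2=x_1^2-x_0^2$, we obtain a real analytic Lorentzian solution to \eqref{eq:EYM} on $\{|x_1^2-x_0^2|<\eps\}\times S^2$. On the wedge $x_1=\varrho\cosh\frac t2$, $x_0=\varrho\sinh\frac t2$, $\varrho>0$, it coincides with $(-U^2dt^2+g_M,A)$. The field $\partial_t=\frac12(x_1\partial_{x_0}+x_0\partial_{x_1})$ has the bifurcate Killing horizon $\{x_1^2=x_0^2\}$, with surface gravity $\frac12$.
\end{proof}

\section{The symmetries and the charge of the solutions}\label{sec:symmetry}

We begin with a remark on radial magnetic fields.

\begin{lemma}\label{lem:radial}
Let $A$ be a nonflat solution to $d_A(UB)=0$ for a metric $d\varrho^2+a(\varrho)^2g_{S^2}$ on $(0,\infty)\times S^2$ and a positive function $U(\varrho)$. If $B=\phi\,d\varrho$, then $F_A=e\otimes c\,\vol_{S^2}$ for a parallel section $e$ with $|e|=1$ and a constant $c\ne0$.
\end{lemma}

\begin{proof}
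We have $F_A=a^2\phi\otimes\vol_{S^2}$. The equation says that $\phi$ is parallel along the spheres. The Bianchi identity says that $a^2\phi$ is parallel along the radial lines.
\end{proof}

Let $(g_M,U,A)$ be the black hole given by Theorem \ref{thm:existence}.

\begin{proposition}\label{prop:isometries}
The isometry group of $(M,g_M)$ is $G$, and $(M,g_M)$ has no nonzero Killing field.
\end{proposition}

\begin{proof}
Taking the trace in \eqref{eq:static} we obtain
\begin{equation}\label{eq:lapse}
\operatorname{Scal}(g_M)=\alpha|B|^2\ge0,\qquad\Delta U=\tfrac12\operatorname{Scal}(g_M)\,U.
\end{equation}
Moreover, $U=0$ on $\Sigma$ and $U\to1$ at infinity. By the maximum principle, $U$ is determined by $g_M$. Then, by \eqref{eq:static}, so is $\langle B\otimes B\rangle$. Hence both are invariant under the isometry group $\mathcal G$ of $g_M$.

Isometries extend to the completion $M\cup\Sigma$, and are determined by their restrictions to the sphere $\Sigma$. So $\mathcal G$ is compact and, by uniformization, acts on $\Sigma$ as a closed subgroup of $O(3)$. It contains $G$. The octahedral and icosahedral groups are maximal among the proper closed subgroups of $O(3)$. Therefore, either $\mathcal G=G$ or $\mathcal G\cong O(3)$.

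Suppose that $\mathcal G\cong O(3)$. Its identity component is transitive on $\Sigma$, and hence on each level set of the distance $\varrho$ to $\Sigma$. As $M\cup\Sigma$ is not compact, all orbits are spheres, $g_M=d\varrho^2+a(\varrho)^2g_{S^2}$ and $U=U(\varrho)$. The rotation $\gamma_1$ has a fixed point $x$ on each orbit. It acts on the tangent plane to the orbit at $x$ with eigenvalues $e^{\pm2\pi i/m}$. By \eqref{eq:angles}, its lift acts on the fiber over $x$ with eigenvalues $1$ and $e^{\pm4\pi i/m}$. For $m=4,5$ these two sets are disjoint. Since $B_x$ intertwines the two actions, it vanishes on the tangent plane.

By the invariance of $\langle B\otimes B\rangle$, the field $B$ vanishes on all planes tangent to the orbits. That is, $B=\phi\,d\varrho$. As $A$ is not flat, Lemmas \ref{lem:radial} and \ref{lem:flux} give $E_0(A)\ge n^2$. This contradicts $E_0(A)\le\Lambda$. So $\mathcal G=G$.

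Now let $Y$ be a Killing field of $M$. The fixed point set $D\cong\R\times S^2$ of a reflection in $O(2)$ is the double of $M\cup\Sigma$. It is complete, analytic and simply connected. By Nomizu's theorem \cite{n}, a Killing field on a connected open subset of such a manifold extends to all of it. So $Y$ generates a flow of isometries of $D$, which preserves each end. The odd extension of $U$ is the only solution to the equation in \eqref{eq:lapse} on $D$ with limits $\pm1$ at the two ends. Hence the flow preserves it, and preserves $M=\{U>0\}$. As $\mathcal G$ is finite, $Y=0$.
\end{proof}

\begin{proposition}\label{prop:charge}
For small $\alpha$, $r^2|F|\to0$ as $r\to\infty$.
\end{proposition}

\begin{proof}
Take $y=r^2\eta_S$ in \eqref{eq:poh}, where $\eta_S(s):=\eta(s/S)$. By \eqref{eq:V}, $\cD(r^2)=2(r-1)k-p$. So
$$\int_\R2(r-1)\,\eta_S\,k\,ds+\int_\R r^2|\eta_S'|\,(p-k)\,ds\le\Lambda+C\alpha<n^2$$
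for small $\alpha$. Since $r^2(k+p)$ is bounded, letting $S\to\infty$ gives $\int rk\,ds<\infty$. Hence $\int r^2|\eta_S'|k\,ds\to0$, and
\begin{equation}\label{eq:limsup}
\limsup_{S\to\infty}\int_\R|\eta_S'|\int_{S^2}|F^{\mathrm t}|^2\,d\omega\,ds<n^2.
\end{equation}

Let $S_j\to\infty$, and pull $A$ back by $r\mapsto S_jr$. By \eqref{eq:decay}, a subsequence converges smoothly on compact subsets of $\R^3\smallsetminus\{0\}$, up to gauge, to a $\rho$-symmetric Yang--Mills connection for the Euclidean metric. Its magnetic field is radial, because $\int rk\,ds<\infty$. If the limit were not flat, Lemmas \ref{lem:radial} and \ref{lem:flux} would give $\int|F^{\mathrm t}|^2d\omega\ge n^2$ on each sphere. This contradicts \eqref{eq:limsup}, as $\int|\eta_S'|\,ds=1$. So every such limit is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a small $\kappa>0$, let $(\mathbf g,A)$ be the solution given by Theorem \ref{thm:existence} with $\alpha=4\kappa^2$. Then $(\alpha^{-1}\mathbf g,A)$ solves \eqref{eq:EYM} with coupling constant $1$. After normalizing $\partial_t$ at infinity, its surface gravity is $\frac12\sqrt\alpha=\kappa$. Statements $(i)$ and $(iii)$ follow from Theorem \ref{thm:critical} and Propositions \ref{prop:isometries} and \ref{prop:charge}.

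To prove $(ii)$, write a Killing field of $\mathbf g$ as $\psi\partial_t+Y$, with $Y$ tangent to $M$. The spatial components of the Killing equation say that $Y(t,\cdot)$ is a Killing field of $g_M$ for each $t$. So $Y=0$, by Proposition \ref{prop:isometries}. The remaining components then give $d\psi=0$.
\end{proof}

\appendix

\section{Two auxiliary results}

\begin{lemma}\label{lem:I}
For both rational maps, $\cI=\int_{S^2}J^2d\omega<\frac{243}{512}n^3$.
\end{lemma}

\begin{proof}
If $R=P_1/P_2$, then
$$J^{1/2}=\frac{|P_1'P_2-P_1P_2'|\,(1+|\zeta|^2)}{|P_1|^2+|P_2|^2}.$$

\emph{The cube.} Here $P_1'P_2-P_1P_2'=4\sqrt3\,\zeta(1-\zeta^4)$. For $x\in S^2$ set $v:=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2\in[0,\frac13]$ and $w:=x_1^2x_2^2x_3^2$. Then
$$\frac{|P_1|^2+|P_2|^2}{(1+|\zeta|^2)^4}=1-v,\qquad\frac{48|\zeta|^2|1-\zeta^4|^2}{(1+|\zeta|^2)^6}=12\prod_{i=1}^3(1-x_i^2)=12(v-w).$$
So $J=12(v-w)/(1-v)^2$. We claim that $J\le24v$ or, equivalently, that $w\ge f(v):=-v+4v^2-2v^3$. For $v\le\frac14$ this holds because $f(v)\le0$. On $[\frac14,\frac13]$ the function $f$ is convex, $f(\frac14)<0$ and $f(\frac13)=\frac1{27}$. So $f(v)\le\frac19(4v-1)$ there, and $\frac19(4v-1)\le w$ by Schur's inequality. This proves the claim.

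The means of $x_1^4x_2^4$ and $x_1^4x_2^2x_3^2$ are $\frac9{945}$ and $\frac3{945}$, so $\int v^2d\omega=\frac1{21}$. Therefore
$$\cI\le\tfrac{576}{21}<28<\tfrac{243}{512}\,4^3.$$

\emph{The dodecahedron.} Here $P_1'P_2-P_1P_2'=14\zeta(\zeta^{10}+11\zeta^5-1)$. For $\zeta=e^{y+i\vp}$,
$$|P_1|^2+|P_2|^2=2e^{7y}(\cosh7y+49\cosh3y-14\sinh2y\cos5\vp).$$
As $2|\sinh2y|\le\cosh3y$, we get
$$J^{1/2}\le\frac{14\cosh y\,(2\cosh5y+11)}{\cosh7y+42\cosh3y}.$$
Writing $\cosh y=1+z$, we have
\begin{multline*}
\frac{\cosh7y+42\cosh3y}{\cosh y}-3(2\cosh5y+11)\\
=4+234z-88z^2-8z^3+368z^4+288z^5+64z^6.
\end{multline*}
This is positive for $z\ge0$, since $z^2$ and $z^3$ are at most $z+z^4$. Hence $J\le(14/3)^2$. As $\int J\,d\omega=7$,
$$\cI\le\tfrac{1372}9<153<\tfrac{243}{512}\,7^3.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:reg}
There exist $\eps_0,C_0>0$ with the following property. Let $B_1$ be the unit ball of $\R^4$, and let $\bb(x,F)$ satisfy
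$$\bb(x,0)=0,\qquad|\partial_F\bb|\le\eps_0,\qquad|\partial_x\bb|\le\eps_0|F|.$$
If $\|A\|_{H^1(B_1)}\le\eps_0$, $d^*A=0$, and $d_A^*(F_A+\bb(x,F_A))=0$ weakly, then $\|A\|_{W^{2,6}(B_{1/2})}\le C_0$.
\end{lemma}

\begin{proof}
Write $\bb(x,F_A)=\beta(x)F_A$, with $\beta$ measurable and $|\beta|\le\eps_0$. Let $\#$ denote products with bounded measurable coefficients. Since $d^*A=0$, the equation has the form
\begin{equation}\label{eq:A}
\Delta A=d^*(\beta\#dA+A\#A)+A\#dA+A\#A\#A.
\end{equation}
For a cutoff $\psi$, the form $v=\psi A$ satisfies
$$\Delta v=d^*(\beta\#dv+A\#v)+A\#dv+A\#A\#v+f,$$
with $f$ bounded in $W^{-1,3}$. We have $\|A\|_{L^4}\le C\eps_0$. By the H\"older and Sobolev inequalities, the terms on the right which contain $v$ define an operator $W^{1,l}_0\to W^{-1,l}$ of norm $O(\eps_0)$, for $l=2$ and for $l=3$. So this linear equation is uniquely solvable in both spaces, and the two solutions coincide. Thus $A$ is bounded in $W^{1,3}_{\rm loc}\subset L^{12}_{\rm loc}$.

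Now $A\#A\in L^6_{\rm loc}$, and the last two terms of \eqref{eq:A} lie in $L^{12/5}_{\rm loc}\subset W^{-1,6}_{\rm loc}$. The interior $W^{1,6}$ estimate for small bounded perturbations of the Laplacian in divergence form bounds $A$ in $W^{1,6}_{\rm loc}\subset L^\infty_{\rm loc}$.

Finally, by the assumptions on $\bb$, each difference quotient $A'$ of $A$ satisfies $\Delta A'=d^*(\beta'\#dA')+f'$, with $|\beta'|\le\eps_0$. Here $A'$ is bounded in $L^6_{\rm loc}$ and $f'$ is bounded in $W^{-1,6}_{\rm loc}$, uniformly in the step. The same estimate bounds $A'$ in $W^{1,6}(B_{1/2})$, and the result follows.
\end{proof}

\end{document}
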